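\documentclass[12pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sE}{\mathsf{E}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
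\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Porter--Thomas law for embedded ensembles]{The Porter--Thomas law for embedded random matrix ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Porter--Thomas law for the $k$-body embedded Gaussian orthogonal and unitary ensembles of K.~K.~Mon and J.~B.~French (1975). For $m$ fermions or bosons and any fixed $2\leq k\leq m$, all but a vanishing proportion of the eigenvectors have asymptotically independent Gaussian components as the number of single-particle states grows. In particular, their inverse participation ratio has the same limit as for a full Gaussian matrix, however large $m$ is compared with $k$.

The law follows from a criterion of fourth moment type and an entanglement estimate. The latter holds for Gaussian interactions on any connected hypergraph, even when the same random matrix is used in several places.
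\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Outline}
Let $m$ identical particles occupy $N$ single-particle states and interact through a Gaussian random $k$-body force. The Hamiltonian is a matrix whose dimension is of order $N^m$, but it depends on only $O(N^{2k})$ random variables. The aim of this article is to show that its typical eigenvectors nevertheless have the Gaussian statistics known from the classical ensembles, as soon as $k\geq2$ (Theorem \ref{main}). The limit is $N\to\infty$, with $k$ and $m$ fixed.

Invariance under rotations of the single-particle space reduces the question to one about entanglement: one has to show that an eigenvector has small overlap with \textit{every} product vector $\phi\otimes\chi$. The best product vector depends on the interaction. For large $m$ it ranges over a set whose dimension far exceeds the number of random variables, so that a union bound is not available.

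We get around this by replicating the factor $\chi$. This shows that, on product vectors, a polynomial in the Hamiltonian can be replaced by a mixture of product operators. The size of that mixture is then controlled by a resolvent inequality in the limiting operator algebra. No local law is needed, and the argument applies to interactions on any connected hypergraph (Theorem \ref{general}).

\subsection{Motivation and related works}
Porter and Thomas \cite{PT56} explained the fluctuations of nuclear resonance widths by treating the underlying amplitudes as Gaussian. For eigenvector components of the Gaussian orthogonal and unitary ensembles (GOE and GUE), this is immediate from invariance. These ensembles, however, correspond to forces among all particles at once. French and Wong \cite{FW70} and Bohigas and Flores \cite{BF71} therefore asked whether the predictions of random matrix theory survive for random two-body forces, and Mon and French \cite{MF75} introduced the embedded ensembles EGOE($k$) and EGUE($k$) as the basic model for this question. We refer to \cite{Brody,BW03,Kota} for surveys.

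For the eigenvectors, the evidence has been numerical or heuristic, and it is not unanimous. Kaplan and Papenbrock \cite{KP00} studied a closely related two-body ensemble. They assumed Porter--Thomas fluctuations around a smooth envelope, and found agreement with the GOE in the bulk of the spectrum and deviations near its edges. Benet, Rupp and Weidenm\"uller \cite{BRW01} argued instead that, for $k\ll m\ll N$, the eigenvectors of the EGUE($k$) are likely to be localized in Fock space, as they had found for $k=1$. We are not aware of a proof of the Porter--Thomas law in the literature for any $2\leq k<m$.

Gaussian eigenvector statistics are known for Wigner matrices \cite{KY13,TV12,BY17}, by methods that use the independence of the entries. For the related Sachdev--Ye--Kitaev model, delocalization bounds were recently obtained in \cite{BC26,He26}. Such bounds do not identify a limit law. For Gaussian matrices acting on some legs of a tensor product, limits of traces and of norms are studied in \cite{CC21,CGvH,Lan16,NP25}.

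Three ideas from earlier work enter our proof. The criterion for normality is a version, for rotated tensors, of the fourth moment theorems of Nualart and Peccati \cite{NuPe05} and Peccati and Tudor \cite{PeTu05}. Bounding a supremum over product vectors by replicating one factor is the symmetric extension method of \cite{DPS04}, which Lancien \cite{Lan16} applied to a single GUE matrix; here it is needed for arbitrary words in such matrices. Finally, our resolvent inequality comes from operator-valued subordination, which goes back to Biane \cite{Bia98} and Voiculescu \cite{Voi00}.

\subsection{General framework}\label{framework}
Fix $\K\in\{\R,\C\}$ and an integer $m\geq2$, and put $\cH=(\K^N)^{\otimes m}$. The tensor factors are called \textit{sites}. Scalar products are linear in the second argument. We write $Z$ for a standard Gaussian variable in $\K$, circular with $\E|Z|^2=1$ if $\K=\C$.

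We are given finitely many \textit{colours} $c$, each with a rank $k_c\geq1$, and independent GOE ($\K=\R$) or GUE ($\K=\C$) matrices $W^c$ on $(\K^N)^{\otimes k_c}$, normalized by
\begin{equation}\label{cov}
\E\bigl[W^c_{xy}W^c_{x'y'}\bigr]=N^{-k_c}\bigl(\delta_{xy'}\delta_{yx'}+\mathbf 1_{(\K=\R)}\,\delta_{xx'}\delta_{yy'}\bigr).
\end{equation}
The event $\Omega_N=\{\max_c\|W^c\|\leq3\}$ has probability tending to one.

A \textit{coupling} $e=(c;i_1,\dots,i_{k_c})$ consists of a colour and an ordered tuple of distinct sites, which form its \textit{support}. The operator $W_e$ acts as $W^c$ on these sites, in the given order, and as the identity on the others. For a finite set $\cE$ of couplings and nonzero real numbers $\lambda_e$, all independent of $N$, we set
\begin{equation}\label{ham}
H=\sum_{e\in\cE}\lambda_eW_e .
\end{equation}
Different couplings may have the same colour. A \textit{cut} is a set $\emptyset\neq A\subsetneq\{1,\dots,m\}$, and a \textit{bridge} of $A$ is a coupling whose support meets both $A$ and its complement $B$. We call $\cE$ \textit{connected} if it contains a bridge of every cut.

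For a unit vector $\psi\in\cH=\cH_A\otimes\cH_B$, the largest Schmidt coefficient is
\[
\sigma_A(\psi)=\max\bigl\{|\langle\psi,\phi\otimes\chi\rangle|:\ \phi\in\cH_A,\ \chi\in\cH_B,\ \|\phi\|=\|\chi\|=1\bigr\}.
\]
If $\K=\R$, let $\kappa(\psi)$ be the largest Euclidean norm of a tensor obtained by contracting one or more disjoint pairs of indices of $\psi$. If $\K=\C$, put $\kappa(\psi)=0$.

\subsection{Main results for the embedded ensembles}
Fix $2\leq k\leq m$. Let $\cF\subset\cH$ be the space of antisymmetric tensors (fermions) or of symmetric tensors (bosons). Its dimension satisfies $D\sim N^m/m!$. The \textit{Fock basis} $\cB$ of $\cF$ consists of the normalized antisymmetrized, respectively symmetrized, products of coordinate vectors.

Let $V$ be a GOE or GUE matrix on the corresponding $k$-particle space. The embedded ensemble is the operator
\begin{equation}\label{emb}
H^{\rm emb}=\sum_{I,J}V_{IJ}\,a_I^\dagger a_J=\sum_{1\leq i_1<\dots<i_k\leq m}V_{(i_1,\dots,i_k)}\qquad\text{on }\cF .
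\end{equation}
Here $a_I^\dagger$ creates the normalized $k$-particle Fock state $I$, and $V_{(i_1,\dots,i_k)}$ is $V$ acting on the indicated sites.

Let $\psi_1,\dots,\psi_D$ be orthonormal eigenvectors of $H^{\rm emb}$, ordered by their eigenvalues. Within each eigenspace the basis is chosen uniformly at random. For a simple eigenvalue this just means a random sign or phase.

\begin{theorem}[Porter--Thomas law]\label{main}
There are deterministic sets $\cG_N\subset\{1,\dots,D\}$ with $|\cG_N|/D\to1$ such that the following hold as $N\to\infty$.
\begin{enumerate}[{\normalfont(i)}]
\item For every continuous $f:\K\to\R$ of polynomial growth and every $\delta>0$,
\[
\max_{\alpha\in\cG_N}\Prob\Bigl(\Bigl|\frac1D\sum_{b\in\cB}f\bigl(\sqrt D\,\langle b,\psi_\alpha\rangle\bigr)-\E f(Z)\Bigr|>\delta\Bigr)\longrightarrow0 .
\]
\item Fix $a,r\geq1$. For each $N$, let $\alpha_1,\dots,\alpha_r\in\cG_N$ be distinct, and let $q_1,\dots,q_a\in\cF$ be deterministic orthonormal vectors with $\sup_N\kappa(q_i)<\infty$. Then
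\[
\bigl(\sqrt D\,\langle q_i,\psi_{\alpha_j}\rangle\bigr)_{i\leq a,\,j\leq r}
\]
converges in distribution to an array of independent copies of $Z$.
\end{enumerate}
\end{theorem}

The condition on $\kappa(q_i)$ is void except for real bosons. It always holds for vectors of the Fock basis, since they have at most $m!$ nonzero entries. Taking $f(z)=|z|^4$ and $f(z)=|z|^2\log|z|^2$ gives the two usual measures of localization.

\begin{cor}\label{ipr}
Let $\gamma$ be Euler's constant. Uniformly over $\alpha\in\cG_N$, in probability,
\begin{align*}
D\sum_{b\in\cB}|\langle b,\psi_\alpha\rangle|^4&\longrightarrow\begin{cases}3,&\K=\R,\\2,&\K=\C,\end{cases}\\
\log D+\sum_{b\in\cB}|\langle b,\psi_\alpha\rangle|^2\log|\langle b,\psi_\alpha\rangle|^2&\longrightarrow\begin{cases}2-\gamma-\log2,&\K=\R,\\1-\gamma,&\K=\C.\end{cases}
\end{align*}
\end{cor}

\begin{remark}
\begin{enumerate}[(a)]
\item The assumption $k\geq2$ is necessary. For $k=1$ and fermions, the eigenvectors are Slater determinants, and a rescaled Fock component converges to $\det(Z_{ij})_{i,j\leq m}/\sqrt{m!}$ with independent copies $Z_{ij}$ of $Z$. The fourth absolute moment of this limit is $(m+1)(m+2)/2$ if $\K=\R$ and $m+1$ if $\K=\C$. So rotation invariance alone does not imply the theorem.
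\item The limits in Corollary \ref{ipr} do not depend on $m$. By a diagonal argument they persist if $m\to\infty$ slowly enough with $N$. In this part of the regime $k\ll m\ll N$, the localization suggested in \cite{BRW01} does not occur for typical eigenvectors.
\item We obtain no rate of convergence, and a prescribed eigenvector, such as the ground state, may be exceptional. Eigenvalue spacings and the case of $m$ proportional to $N$ are not treated here.
\end{enumerate}
\end{remark}

\subsection{Main results for general interactions}
Theorem \ref{main} is deduced from the first part of the next statement.

\begin{theorem}\label{general}
Let $H$ be given by \eqref{ham}, with $\cE$ connected.
\begin{enumerate}[{\normalfont(i)}]
\item For every cut $A$ and any measurably chosen orthonormal family $(\psi_\alpha)$ of eigenvectors of $H$,
\[
\lim_{N\to\infty}N^{-m}\,\E\sum_\alpha\sigma_A(\psi_\alpha)^2=0 .
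\]
\item If an eigenbasis of $H$ is chosen as in Theorem \ref{main}, then part {\rm(i)} of that theorem holds with $D=N^m$, with $\cB$ the coordinate basis of $\cH$, and with suitable sets $\cG_N$ such that $|\cG_N|/D\to1$.
\end{enumerate}
\end{theorem}

\begin{remark}
Giving each coupling its own colour yields the tensor GUE models of \cite{CGvH} and their real analogues. A single colour on the pairs $(i,i+1)$, $i\in\mathbb Z/m\mathbb Z$, yields a translation invariant spin chain with large local dimension. Connectedness cannot be dropped from (i), since otherwise $H$ has an eigenbasis of product vectors for some cut.
\end{remark}

\noindent\textbf{Plan of the paper.} Section \ref{diagrams} sets up the diagram expansion and the limiting algebra. Section \ref{product} introduces the decomposition along a cut and states two abstract results. The main theorems are proved in Section \ref{proofs}, and the lemmas and propositions in Section \ref{technical}.

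\section{Some diagram calculus for Gaussian couplings}\label{diagrams}

\subsection{Words, pairings and notation}
In this subsection the couplings live on an arbitrary finite set of $v$ sites, and $\tr=N^{-v}\Tr$. For a word $w=e_1\cdots e_n$ of couplings, put $W_w=W_{e_1}\cdots W_{e_n}$.

A \textit{partial pairing} of $w$ is a set of disjoint pairs of positions, the two letters in each pair having the same colour. If $\K=\R$, each pair is also marked \textit{straight} or \textit{twisted}, according to the first or second term of \eqref{cov}. If $\K=\C$, all pairs are straight. A \textit{pairing} is a partial pairing that covers every position.

A pairing $\pi$ defines a ribbon graph $\Gamma(w,\pi)$ with one disc for each site. A letter $(c;i_1,\dots,i_k)$ has $k$ \textit{legs}, the $j$-th of which is attached to the disc $i_j$. The legs on a disc are numbered in the order of the word. The \textit{address} of a leg is its disc together with this number. Each pair of $\pi$ joins the $j$-th legs of its two letters by a ribbon, for every $j$, and these ribbons are twisted if the pair is. We regard a ribbon graph as a marked matching of addresses; it does not record the word.

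If $\Gamma$ has $\ell$ ribbons and $f$ boundary components, put $\Delta(\Gamma)=v+\ell-f$. In Wick's formula each ribbon contributes a factor $N^{-1}$ and each boundary component a free index. Hence
\begin{equation}\label{genus}
\E\tr W_w=\sum_\pi N^{-\Delta(\Gamma(w,\pi))}.
\end{equation}
By Euler's formula, $\Delta=2(v-v_0)+g$, where $v_0$ is the number of connected components and $g\geq0$ is the sum of their Euler genera. So $\Delta=0$ exactly when all ribbons are straight loops and the loops on each disc do not cross. This means that $\pi$ is \textit{admissible}: every pair is straight and consists of two equal letters, and the letters of two crossing pairs have disjoint supports.

\subsection{The limiting algebra}
For each $e\in\cE$ introduce a copy $e'$ with the same tuple of sites and a new colour of its own, and let $\cE'$ be the set of copies. Let $\mathbb M$ be the monoid generated by $\cE\cup\cE'$, subject to $ef=fe$ whenever $e$ and $f$ have disjoint supports. On $\ell^2(\mathbb M)$ define $l_e\delta_w=\delta_{ew}$ and $s_e=l_e+l_e^*$. Then $\|s_e\|\leq2$ and
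\[
l_e^*l_f=\mathbf 1_{(e=f)}+\mathbf 1_{(e,f\text{ have disjoint supports})}\,l_fl_e^* .
\]
Write $s_w=s_{e_1}\cdots s_{e_n}$ and $\tau(x)=\langle\delta_\emptyset,x\delta_\emptyset\rangle$. Expanding $s_w$ and moving each $l_e^*$ to the right gives the Wick formula for mixed commutation relations \cite{Spe93,BS94}:
\begin{equation}\label{limit}
\tau(s_w)=\#\{\text{admissible pairings of }w\}=\lim_{N\to\infty}\E\tr W_w .
\end{equation}
Thus $\tau$ is a trace on the von Neumann algebra generated by the $s_e$.

For $\cI\subset\cE\cup\cE'$, let $\cA_\cI$ be the von Neumann algebra generated by the $s_e$, $e\in\cI$. If $w$ is a word in $\cI$, then $s_w\delta_\emptyset$ equals $\delta_w$ plus a combination of shorter words in $\cI$. Hence the closure of $\cA_\cI\delta_\emptyset$ is spanned by the words in $\cI$. In particular $\delta_\emptyset$ is a cyclic trace vector, so $\tau$ is faithful. Moreover, the trace-preserving conditional expectations $\sE_\cI$ onto $\cA_\cI$ are coordinate projections of $\ell^2(\mathbb M)$, so that $\sE_\cI\sE_\cJ=\sE_{\cI\cap\cJ}$.

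For $\cI\subset\cE$ and a word $w$ in $\cE$, let $w^\cI$ be obtained by replacing each letter outside $\cI$ by its copy. Then
\begin{equation}\label{copy}
\tau(s_{w^\cI}\,y)=\tau\bigl(\sE_\cI(s_w)\,y\bigr),\qquad y\in\cA_\cE .
\end{equation}
Indeed, $s_{w^\cI}\in\cA_{\cI\cup\cE'}$ gives $\sE_\cE(s_{w^\cI})=\sE_\cI(s_{w^\cI})$. The latter equals $\sE_\cI(s_w)$, because $\tau(s_{w^\cI}s_u)=\tau(s_ws_u)$ for every word $u$ in $\cI$, by \eqref{limit}.

\subsection{Two useful estimates}
The following lemmas are proved in Section \ref{technical}. We write $\|x\|_2=\tau(x^*x)^{1/2}$, $\im x=(x-x^*)/(2i)$ and
\[
h=\sum_{e\in\cE}\lambda_es_e .
\]

\begin{lemma}\label{count}
There is an absolute constant $C_0$ such that, for $1\leq\ell\leq N$,
\[
\sum_\Gamma N^{-\Delta(\Gamma)}\leq2^vC_0^\ell ,
\]
where the sum runs over all ribbon graphs with $v$ labelled discs and $\ell$ ribbons, straight or twisted.
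\end{lemma}

\begin{lemma}\label{resolvent}
Let $e\in\cE$ and $\cI\subset\cE\setminus\{e\}$. For every $z\in\C$ with $\im z>0$,
\[
\bigl\|\sE_\cI\bigl(\im\,(h-z)^{-1}\bigr)\bigr\|_2\leq|\lambda_e|^{-1}.
\]
\end{lemma}

\section{Polynomials tested on product vectors}\label{product}

\subsection{A decomposition constructed via Wick products}
Fix a cut $A$ with complement $B$, and let $\cI\subset\cE$ be the set of couplings that are not bridges. In this subsection and in Proposition \ref{abstract1} we complexify all spaces, which does not change $\sigma_A$. For operators on $\cH_A\otimes\cH_B$ define
\begin{align*}
\|T\|_\wedge&=\inf\Bigl\{\sum_i\|X_i\|\,\|Y_i\|:\ T=\sum_iX_i\otimes Y_i\Bigr\},\\
\|R\|_\vee&=\sup\bigl\{|\langle u',Ru\rangle|:\ u,u'\text{ unit product vectors}\bigr\}.
\end{align*}
The norm $\|\cdot\|_\wedge$ is submultiplicative and dominates the operator norm. Since a product operator maps product vectors to product vectors,
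\begin{equation}\label{ideal}
\|T_1RT_2\|_\vee\leq\|T_1\|_\wedge\,\|R\|_\vee\,\|T_2\|_\wedge .
\end{equation}

Let $w=e_1\cdots e_n$ be a word in $\cE$. Each entry of $W_w$ is a sum of products $\xi_1\cdots\xi_n$, where $\xi_t$ is an entry of $W_{e_t}$. We expand these products into Wick products \cite[Chapter 3]{Jan97}:
\[
\xi_1\cdots\xi_n=\sum_\pi\ \prod_{\{t,t'\}\in\pi}\E[\xi_t\xi_{t'}]\ :\!\prod_{t\text{ not covered by }\pi}\xi_t\!:\ ,
\]
where $\pi$ runs over sets of disjoint pairs. Let $W_w^\flat$ be the part of $W_w$ coming from those $\pi$ that cover every bridge in $w$, and put $W_w^\circ=W_w-W_w^\flat$.

The expectation of a product of Wick products is the sum over the pairings that have no pair inside a single factor. Consequently, \eqref{genus} has the following variants for a word $w_1\cdots w_r$ divided into $r$ blocks.
\begin{itemize}
\item[($\flat$)] $\E\tr(W^\flat_{w_1}\cdots W^\flat_{w_r})$ is the sum of $N^{-\Delta}$ over the pairings in which every bridge is paired inside its own block.
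\item[($\circ$)] $\E\tr(W^\circ_{w_1}\cdots W^\circ_{w_r})$ is the sum of $N^{-\Delta}$ over the pairings in which every block contains a bridge paired outside that block.
\end{itemize}

For a real polynomial $p$, multiply out $p(H)=\sum_wa_wW_w$ without using any relations, and set
\[
T_p=\sum_wa_wW_w^\flat,\qquad R_p=\sum_wa_wW_w^\circ .
\]
Taking adjoints reverses words, and $a_w$ is real and invariant under reversal. So $p(H)=T_p+R_p$ is a decomposition into self-adjoint operators.

\begin{prop}\label{decomp}
For every real polynomial $p$:
\begin{itemize}
\item[\rm(a)] there is $K_p\geq1$, independent of $N$, such that $\|T_p\|_\wedge\leq K_p$ on $\Omega_N$;
\item[\rm(b)] $\displaystyle\lim_{N\to\infty}\E\tr T_p^2=\|\sE_\cI(p(h))\|_2^2$;
\item[\rm(c)] $\displaystyle\lim_{N\to\infty}\E\|R_p\|_\vee=0$.
\end{itemize}
\end{prop}

\subsection{Abstract results for tensors}
The first result turns such a decomposition into a bound on Schmidt coefficients.

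\begin{prop}\label{abstract1}
For $K\geq1$ and $\delta\in(0,1)$ there is a constant $C(K,\delta)$ with the following property. Let $T,R$ be self-adjoint operators on $\cH_A\otimes\cH_B$ with $T+R\geq0$ and $\|T\|_\wedge\leq K$. If $\psi_1,\dots,\psi_n$ are orthonormal eigenvectors of $T+R$ with eigenvalues at least $1/2$, then
\[
\sum_{i=1}^n\sigma_A(\psi_i)^2\leq n\bigl(20\delta+C(K,\delta)\|R\|_\vee\bigr)+\frac4{\delta^2}\Tr T^2 .
\]
\end{prop}

The second result is the criterion for normality. Let $U$ be Haar distributed on the orthogonal ($\K=\R$) or unitary ($\K=\C$) group of $\K^N$. For a unit vector $\psi\in\cH$ put
\[
\varrho(\psi)=\max\Bigl\{\kappa(\psi),\ \max_{A\text{ a cut}}\sigma_A(\psi)\Bigr\}.
\]
The symmetric group $\mathbb S_m$ acts on $\cH$ by permuting the sites.

\begin{prop}\label{abstract2}
Let $q_1,\dots,q_n,\psi_1,\dots,\psi_n\in\cH$ be deterministic unit vectors, not necessarily distinct. Suppose that $\kappa(q_i)\leq K$ for some $K\geq1$, and that $\varrho:=\max_i\varrho(\psi_i)\leq1$. Put
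\[
X_i=N^{m/2}\langle q_i,U^{\otimes m}\psi_i\rangle,\qquad C_{ij}=\sum_{\theta\in\mathbb S_m}\langle q_i,\theta q_j\rangle\langle\theta\psi_j,\psi_i\rangle .
\]
Then, for $0\leq a\leq n$,
\[
\E\bigl[X_1\cdots X_a\overline{X_{a+1}}\cdots\overline{X_n}\bigr]=\sum_\pi\prod_{\{i<j\}\in\pi}C_{ij}+O\bigl(\varrho+N^{-1}\bigr).
\]
Here $\pi$ runs over all perfect matchings of $\{1,\dots,n\}$ if $\K=\R$, and over those matching $\{1,\dots,a\}$ with its complement if $\K=\C$. The implied constant depends only on $m$, $n$ and $K$.
\end{prop}

\begin{remark}
Let $\K=\C$, let $q$ be a product of distinct coordinate vectors, and let $\rho_A$ be the reduced density matrix of $\psi$ on $A$. Formula \eqref{wein} below gives
\[
N^{2m}\,\E|\langle q,U^{\otimes m}\psi\rangle|^4=2+\sum_{A\text{ a cut}}\Tr\rho_A^2+O(N^{-1}).
\]
Since $\sigma_A(\psi)^4\leq\Tr\rho_A^2\leq\sigma_A(\psi)^2$, the condition $\varrho(\psi)\to0$ is equivalent to the convergence of this fourth moment to $2$. As in \cite{NuPe05,PeTu05}, the individual fourth moments thus force joint normality.
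\end{remark}

\section{Proofs of main results}\label{proofs}

\subsection{Proof of Theorem \ref{general}(i)}
Fix a cut $A$ and a bridge $e\in\cE$, and put $\Lambda=3\sum_{f\in\cE}|\lambda_f|$. Then $\|h\|\leq\Lambda$, and $\|H\|\leq\Lambda$ on $\Omega_N$.

Let $\epsilon,\delta\in(0,1)$. Partition $[-\Lambda,\Lambda]$ into $J\leq\Lambda/\epsilon+1$ intervals $I_j\subset[x_j-\epsilon,x_j+\epsilon]$. The function
\[
g_j(x)=\epsilon\,\im\frac1{x-x_j-i\epsilon}=\frac{\epsilon^2}{(x-x_j)^2+\epsilon^2}
\]
is positive, and it is at least $1/2$ on $I_j$. Choose real polynomials $p_j$ with $g_j\leq p_j\leq g_j+\epsilon$ on $[-\Lambda,\Lambda]$. By Proposition \ref{decomp}(b) and Lemma \ref{resolvent},
\begin{equation}\label{small}
\lim_{N\to\infty}\E\tr T_{p_j}^2=\|\sE_\cI(p_j(h))\|_2^2\leq\epsilon^2\bigl(1+|\lambda_e|^{-1}\bigr)^2 .
\end{equation}

On $\Omega_N$ we have $p_j(H)\geq0$. So Proposition \ref{abstract1} applies, with $K=\max_jK_{p_j}$, to $T_{p_j}$, $R_{p_j}$ and those $\psi_\alpha$ whose eigenvalue lies in $I_j$. There are at most $N^m$ vectors altogether. Summing over $j$ gives, on $\Omega_N$,
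\[
N^{-m}\sum_\alpha\sigma_A(\psi_\alpha)^2\leq20\delta+C(K,\delta)\sum_{j=1}^J\|R_{p_j}\|_\vee+\frac4{\delta^2}\sum_{j=1}^J\tr T_{p_j}^2 .
\]
Outside $\Omega_N$ the left side is at most $1$. By Proposition \ref{decomp}(c) and \eqref{small},
\[
\limsup_{N\to\infty}N^{-m}\,\E\sum_\alpha\sigma_A(\psi_\alpha)^2\leq20\delta+\frac{4(\Lambda\epsilon+\epsilon^2)}{\delta^2}\bigl(1+|\lambda_e|^{-1}\bigr)^2 .
\]
Let $\epsilon\downarrow0$ and then $\delta\downarrow0$. \qed

\subsection{Proof of Theorem \ref{main}}
Take a single colour of rank $k$, with matrix $W$. Let $\cE$ consist of all ordered $k$-tuples of distinct sites, and let $\lambda_e=1/k!$. Since $k\geq2$, this set is connected. The operator $H$ commutes with $\mathbb S_m$, so it preserves $\cF$.

Let $\Pi$ be the orthogonal projection of $(\K^N)^{\otimes k}$ onto the $k$-particle space. Then $V=\Pi W\Pi$ is a GOE or GUE matrix on that space. Vectors of $\cF$ are fixed by $\Pi$ acting on any $k$ sites, so the compressions of $W_e$ and $V_e$ to $\cF$ agree. Also, $V_e$ does not depend on the order of the sites in $e$. Hence the restriction of $H$ to $\cF$ is \eqref{emb}, and Theorem \ref{general}(i) applies to $\psi_1,\dots,\psi_D$.

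The linear map that contracts $t\geq1$ given pairs of indices has squared Hilbert--Schmidt norm $N^{m-t}$. Therefore $\sum_\alpha\kappa(\psi_\alpha)^2=O(N^{m-1})$, and we obtain
\[
\epsilon_N:=\frac1D\sum_{\alpha=1}^D\E\,\varrho(\psi_\alpha)^2\longrightarrow0 .
\]
Put $\cG_N=\{\alpha:\E\,\varrho(\psi_\alpha)^2\leq\epsilon_N^{1/2}\}$. By Markov's inequality, $|\cG_N|\geq(1-\epsilon_N^{1/2})D$ and
\begin{equation}\label{good}
\Prob\bigl(\varrho(\psi_\alpha)>\epsilon_N^{1/8}\bigr)\leq\epsilon_N^{1/4},\qquad\alpha\in\cG_N .
\end{equation}
Take $U$ independent of the eigenvectors. The law of $H$ is invariant under conjugation by $U^{\otimes m}$. By our choice of eigenbasis, $(U^{\otimes m}\psi_\alpha)_\alpha$ has the same law as $(\psi_\alpha)_\alpha$. It thus suffices to treat the rotated vectors, and we do so conditionally on $(\psi_\alpha)_\alpha$.

\smallskip
\noindent\textit{Part} (ii). For $q,q',\psi,\psi'\in\cF$,
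\[
\sum_{\theta\in\mathbb S_m}\langle q,\theta q'\rangle\langle\theta\psi',\psi\rangle=m!\,\langle q,q'\rangle\langle\psi',\psi\rangle ,
\]
and $m!\,DN^{-m}\to1$. Consider the event that $\varrho(\psi_{\alpha_j})\leq\epsilon_N^{1/8}$ for all $j\leq r$, whose probability tends to one by \eqref{good}. By Proposition \ref{abstract2}, each conditional mixed moment of the array $(\sqrt D\langle q_i,U^{\otimes m}\psi_{\alpha_j}\rangle)_{i,j}$ converges, uniformly on this event, to the corresponding moment of independent copies of $Z$. The method of moments gives (ii).

\smallskip
\noindent\textit{Part} (i). Let $\alpha=\alpha_N\in\cG_N$ be any sequence. Put $Y_b=\sqrt D\langle b,U^{\otimes m}\psi_\alpha\rangle$ and, for integers $i,j\geq0$,
\[
M_{ij}=\frac1D\sum_{b\in\cB}Y_b^{\,i}\,\overline{Y_b}^{\,j}.
\]
On the event $\varrho(\psi_\alpha)\leq\epsilon_N^{1/8}$, the conditional moments of $(Y_b,Y_{b'})$ converge to those of two independent copies of $Z$, uniformly over $b\neq b'$. The terms with $b=b'$ contribute $O(1/D)$ to the conditional second moment of $M_{ij}$. So the conditional mean of $M_{ij}$ tends to $\E[Z^i\overline Z^j]$ and its conditional variance tends to zero.

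By \eqref{good}, all moments of the empirical measure $D^{-1}\sum_b\delta_{Y_b}$ converge in probability to those of $Z$. Every subsequence has a further subsequence along which they all converge almost surely. Along it, the integral of any continuous function of polynomial growth converges as well, because the law of $Z$ is determined by its moments. As $(\alpha_N)$ was arbitrary, (i) follows. \qed

\subsection{Proof of Theorem \ref{general}(ii)}
Define $\cG_N$, $Y_b$ and $M_{ij}$ as above, with $D=N^m$. For all but a proportion $O(1/N)$ of the pairs $(b,b')$ of coordinate basis vectors, the $2m$ indices are distinct. For such a pair, $\langle b,\theta b'\rangle=0$ and $\langle b,\theta b\rangle=\langle b',\theta b'\rangle=\mathbf 1_{(\theta=\mathrm{id})}$. Proposition \ref{abstract2} then gives the moments of two independent copies of $Z$ in the limit. For the other pairs it gives bounded moments, since $\kappa(b)\leq1$. The rest of the argument is unchanged. \qed

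\section{Proofs of technical and auxiliary results}\label{technical}

\subsection{Proof of Lemma \ref{count}}
Fix the numbers $n_1,\dots,n_v$ of legs on the discs. They sum to $2\ell$, so there are at most $2^{2\ell+v}$ choices. Let $X$ be an $N\times N$ GOE matrix. Apply \eqref{genus} with $\K=\R$ and one colour of rank one, to a word with $n_i$ letters at the site $i$. This shows that the sum of $N^{-\Delta(\Gamma)}$ over all ribbon graphs with these numbers of legs equals
\[
\E\prod_{i=1}^v\frac1N\Tr X^{n_i}\leq\E\|X\|^{2\ell}.
\]
The bound $\Prob(\|X\|\geq2+t)\leq2e^{-Nt^2/4}$ (see \cite{DS01}) gives $\E\|X\|^{2\ell}\leq C^\ell$ for $\ell\leq N$, with an absolute constant $C$. Take $C_0=4C$. \qed

\subsection{Proof of Lemma \ref{resolvent}}
Conditional expectations contract $\|\cdot\|_2$, so we may assume that $\cI=\cE\setminus\{e\}$. Write $\lambda=\lambda_e$, and let $\cL\subset\cI$ be the set of couplings whose support is disjoint from that of $e$.

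Let $w$ be a word in $\cE$ and $u$ a word in $\cI$. In an admissible pairing of $ewu$, the first letter is paired with an occurrence of $e$ in $w$, say $w=w_1ew_2$. Another pair crosses this one if it has exactly one end in $w_1$, which is allowed precisely when its letter lies in $\cL$. So the possible choices for the other pairs are the admissible pairings of $w_1^\cL w_2u$. By \eqref{limit} and \eqref{copy},
\[
\tau(s_es_ws_u)=\sum_{w=w_1ew_2}\tau\bigl(\sE_\cL(s_{w_1})\,s_{w_2}s_u\bigr).
\]
As $u$ is arbitrary, $\sE_\cI(s_es_w)=\sum_{w=w_1ew_2}\sE_\cL(s_{w_1})\sE_\cI(s_{w_2})$. By linearity,
\[
\sE_\cI(s_eh^n)=\lambda\sum_{i+j=n-1}\sE_\cL(h^i)\,\sE_\cI(h^j).
\]

Put $G=(h-z)^{-1}$ and $M=\sE_\cI(G)$. For large $|z|$ we have $G=-\sum_{n\geq0}z^{-n-1}h^n$, and hence
\[
\sE_\cI(s_eG)=-\lambda\,\sE_\cL(G)\,M .
\]
By analytic continuation this holds whenever $\im z>0$. Applying $\sE_\cI$ to $(h-z)G=1$ now gives
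\[
\bigl(h-\lambda s_e-z-\lambda^2\sE_\cL(G)\bigr)M=1 .
\]
The first factor has the form $P-iQ$, where $P$ is self-adjoint and
\[
Q=\im z+\lambda^2Y,\qquad Y=\sE_\cL(\im G)\geq0 .
\]
The operator $Q\in\cA_\cL$ is positive and invertible. With $P_1=Q^{-1/2}PQ^{-1/2}$ we get $M=Q^{-1/2}(P_1-i)^{-1}Q^{-1/2}$, and so
\[
0\leq\im M=Q^{-1/2}(1+P_1^2)^{-1}Q^{-1/2}\leq Q^{-1}.
\]
Since $\sE_\cL(\im M)=Y$, it follows that
\[
\|\im M\|_2^2\leq\tau\bigl((\im M)\,Q^{-1}\bigr)=\tau\bigl(Y(\im z+\lambda^2Y)^{-1}\bigr)\leq\lambda^{-2}.
\]
This is the claim, because $\im M=\sE_\cI(\im G)$. \qed

\subsection{Proof of Proposition \ref{decomp}}
\textit{Part} (a). Let $w$ have length $n$, and expand the Wick products in $W_w^\flat$ back into ordinary products. This writes $W_w^\flat$ as a linear combination, with coefficients independent of $N$, of operators $W_{w,\pi}$. Here $\pi$ is a partial pairing that covers every bridge, and $W_{w,\pi}$ is obtained from $W_w$ by replacing the two entries in each pair by the corresponding term of \eqref{cov}.

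Let $O=O_1\otimes\dots\otimes O_k$, with independent Haar orthogonal $N\times N$ matrices $O_i$. Then
\[
N^{-k}\delta_{xy'}\delta_{yx'}=\E\bigl[O_{xy}(O^T)_{x'y'}\bigr],\qquad N^{-k}\delta_{xx'}\delta_{yy'}=\E\bigl[O_{xy}O_{x'y'}\bigr].
\]
Use an independent copy of $O$ for each pair. Then $W_{w,\pi}$ becomes an average, over these copies, of products of $n$ factors. Each factor is either a tensor product of orthogonal matrices on single sites, or some $W_e$ with $e$ not a bridge. In both cases it is a product operator across the cut, of norm at most $3$ on $\Omega_N$. Thus $\|W_{w,\pi}\|_\wedge\leq3^n$ on $\Omega_N$, which proves (a).

\smallskip
\noindent\textit{Part} (b). By rule ($\flat$), $\E\tr(W_w^\flat W_u^\flat)$ converges to the number of admissible pairings of $wu$ in which every bridge is paired inside its own block. These are the admissible pairings of $w^\cI u$. By \eqref{limit} and \eqref{copy}, their number is $\tau(\sE_\cI(s_w)s_u)$. Summing with the coefficients $a_wa_u$ gives (b).

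\smallskip
\noindent\textit{Part} (c). It suffices to treat $R=W_w^\circ$ for a fixed word $w$ that contains a bridge, since $W_w^\circ=0$ otherwise. Let $w$ have $n$ letters and $\nu$ legs.

\smallskip
\noindent\textit{Step 1: replication.} Fix $L\geq1$. Take the set of sites $A\sqcup B_1\sqcup\dots\sqcup B_L$, where the $B_j$ are copies of $B$, and let $v$ be its cardinality. Let $R_j$ be $R$ acting on $A\sqcup B_j$, with the same Gaussian matrices for every $j$, and put $S=R_1+\dots+R_L$. For unit vectors $\phi,\phi'\in\cH_A$ and $\chi\in\cH_B$,
\[
\langle\phi'\otimes\chi^{\otimes L},S(\phi\otimes\chi^{\otimes L})\rangle=L\,\langle\phi'\otimes\chi,R(\phi\otimes\chi)\rangle .
\]
The norm of a sesquilinear form on $\cH_B$ is at most twice its numerical radius. Therefore
\begin{equation}\label{extend}
\|R\|_\vee\leq2\|S\|/L .
\end{equation}

Now expand $(SS^*)^r$ for an integer $r\geq1$. Each sequence of labels $\mathbf j=(j_1,\dots,j_{2r})\in\{1,\dots,L\}^{2r}$ gives a word with $2r$ blocks. The $t$-th block is $w$ for odd $t$ and the reverse of $w$ for even $t$, placed on $A\sqcup B_{j_t}$. The derivation of rule ($\circ$) applies unchanged on the enlarged set of sites, and yields
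\begin{equation}\label{moment}
\E\|S\|^{2r}\leq\E\Tr(SS^*)^r=N^v\sum_{(\mathbf j,\pi)}N^{-\Delta(\Gamma(\mathbf j,\pi))}.
\end{equation}
Here $\pi$ runs over the pairings in which every block has a bridge paired outside that block. Each graph $\Gamma(\mathbf j,\pi)$ has $r\nu$ ribbons.

\smallskip
\noindent\textit{Step 2: a given graph $\Gamma$ occurs at most $2(n+1)^{2r}L^r$ times in \eqref{moment}.} The graph and the labels together determine $\pi$, so it is enough to count the sequences $\mathbf j$.

Call a block \textit{backward} if one of its bridges is paired with a letter of an earlier block, and \textit{forward} if one is paired with a letter of a later block. Every block is of at least one kind. Suppose first that at least $r$ blocks are backward. For each backward block, record the position within the block of one such bridge. For every other block, record its label. There are at most $(n+1)^{2r}L^r$ possible records.

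We claim that $\Gamma$ and the record determine $\mathbf j$. Suppose that $j_1,\dots,j_{t-1}$ are known and that block $t$ is backward. We then know the addresses of all legs in the earlier blocks. We also know the addresses of the legs of block $t$ at sites of $A$, since these do not depend on any label. The recorded bridge has a leg at a site of $A$, say its $i$-th leg, and a leg at a site of $B_{j_t}$, say its $i'$-th leg. Following the ribbon of $\Gamma$ from the $i$-th leg identifies the earlier letter paired with the bridge. Following the ribbon from the $i'$-th leg of that earlier letter leads to a site of $B_{j_t}$, which reveals $j_t$. The claim follows by induction on $t$.

If at least $r$ blocks are forward, the same argument works from right to left. Indeed, $\Gamma$ gives the total number of legs on each disc, so addresses can be computed from the end of the word. This completes Step 2.

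\smallskip
\noindent\textit{Step 3: conclusion.} Take $r=\lceil v\log(2N)\rceil$. Then $(2N)^v\leq\exp(r)$, and $r\nu\leq N$ for large $N$. By \eqref{moment}, Step 2 and Lemma \ref{count},
\[
\E\|S\|^{2r}\leq2\exp(r)\,(n+1)^{2r}L^rC_0^{r\nu}.
\]
Hence $\E\|S\|\leq C_w\sqrt L$ for large $N$, where $C_w$ depends only on $w$. By \eqref{extend},
\[
\limsup_{N\to\infty}\E\|R\|_\vee\leq2C_w/\sqrt L .
\]
Letting $L\to\infty$ proves (c). \qed

\subsection{Proof of Proposition \ref{abstract1}}
Choose a real polynomial $g$ within $\delta/K$ of the function $\max(1-|x|/\delta,0)$ on $[-K,K]$. On this interval,
\[
|x|\,g(x)^2\leq4\delta,\qquad(1-g(x))^2\leq2x^2/\delta^2+2\delta^2 .
\]
The spectrum of $T$ lies in $[-K,K]$. By submultiplicativity, $\|g(T)\|_\wedge\leq C_1$ for a constant $C_1$ depending only on $K$ and $\delta$.

Let $u$ be a unit product vector and put $y=g(T)u$. Since $T+R\geq0$ and the eigenvalue of $\psi_i$ is at least $1/2$, inequality \eqref{ideal} gives
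\[
|\langle\psi_i,y\rangle|^2\leq2\langle y,(T+R)y\rangle\leq8\delta+2C_1^2\|R\|_\vee .
\]
On the other hand,
\[
|\langle\psi_i,u-y\rangle|^2\leq\|(1-g(T))\psi_i\|^2\leq2\delta^{-2}\|T\psi_i\|^2+2\delta^2 .
\]
Combining the two bounds and maximizing over $u$, we get
\[
\sigma_A(\psi_i)^2\leq20\delta+4C_1^2\|R\|_\vee+4\delta^{-2}\|T\psi_i\|^2 .
\]
It remains to sum over $i$ and use $\sum_i\|T\psi_i\|^2\leq\Tr T^2$. \qed

\subsection{Proof of Proposition \ref{abstract2}}
If $\K=\R$ and $mn$ is odd, or if $\K=\C$ and $2a\neq n$, then the expectation vanishes and the sum is empty. Otherwise we use the Weingarten formula with its leading asymptotics \cite{CS06}. For a fixed number $2\ell$ of entries of $U$, half of them conjugated in the complex case, it states that
\[
\E\prod_{t=1}^{2\ell}U^{\#}_{x_ty_t}=N^{-\ell}\sum_{\mathfrak p,\mathfrak p'}\delta_{\mathfrak p}(x)\,\delta_{\mathfrak p'}(y)\bigl(\mathbf 1_{(\mathfrak p=\mathfrak p')}+O(N^{-1})\bigr).
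\]
Here $\#$ indicates the prescribed conjugations, and $\mathfrak p,\mathfrak p'$ run over the perfect matchings of the factors, which in the complex case must match conjugated with unconjugated factors. The symbol $\delta_{\mathfrak p}(x)$ is $1$ if $x$ is constant on each pair of $\mathfrak p$ and $0$ otherwise. The error terms do not depend on $x$ and $y$.

With $2\ell=mn$, this gives
\begin{equation}\label{wein}
\E\bigl[X_1\cdots X_a\overline{X_{a+1}}\cdots\overline{X_n}\bigr]=\sum_{\mathfrak p,\mathfrak p'}\overline{\mathfrak p(q)}\,\mathfrak p'(\psi)\bigl(\mathbf 1_{(\mathfrak p=\mathfrak p')}+O(N^{-1})\bigr).
\end{equation}
Here $\mathfrak p(\psi)$ is the complete contraction of $\psi_1\otimes\dots\otimes\psi_a\otimes\overline{\psi_{a+1}}\otimes\dots\otimes\overline{\psi_n}$ along $\mathfrak p$, and $\mathfrak p(q)$ is defined in the same way.

Regard $\mathfrak p$ as an $m$-regular multigraph on $\{1,\dots,n\}$. By the Cauchy--Schwarz inequality, contracting indices between two different tensors gives a tensor whose norm is at most the product of their norms. Contract the loops first, and then add the vertices one at a time. This shows that $|\mathfrak p(q)|\leq K^n$ and $|\mathfrak p(\psi)|\leq1$, and that $|\mathfrak p(\psi)|\leq\varrho$ if $\mathfrak p$ has a loop. Loops occur only when $\K=\R$.

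Suppose that $\mathfrak p$ has no loop, but has a component with at least three vertices. Then some vertex $i$ has two distinct neighbours. Let $j$ be one of them, and let $A$ be the set of indices of $\psi_i$ joined to $j$. This set is a cut. View the tensor at $i$ as a matrix $\Psi$ with row indices in $A$ and column indices in the complement, so that $\|\Psi\|=\sigma_A(\psi_i)$. View the tensor at $j$ as a matrix $M_1$, and contract all the remaining tensors among themselves to a matrix $M_2$. In both cases the row indices are those joined to $i$. Both matrices have Hilbert--Schmidt norm at most $1$, so
\[
|\mathfrak p(\psi)|=|\Tr(M_1^T\Psi M_2)|\leq\sigma_A(\psi_i)\leq\varrho .
\]

Up to $O(\varrho+N^{-1})$, the only terms left in \eqref{wein} are those with $\mathfrak p=\mathfrak p'$ in which there is no loop and every component has two vertices. Such a $\mathfrak p$ consists of a perfect matching $\pi$ as in the statement, together with a permutation $\theta\in\mathbb S_m$ for each of its pairs. Summing over these permutations gives $\prod_{\{i<j\}\in\pi}C_{ij}$. \qed

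\end{document}
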